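\documentclass[11pt,a4paper]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\DD}{\mathbb D}
\newcommand{\A}{\mathcal A}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\Ham}{\mathcal H}
\newcommand{\I}{\mathcal I}
\newcommand{\J}{\mathcal J}
\newcommand{\R}{\mathcal R}
\newcommand{\T}{\mathcal T}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\newcommand{\one}{\mathbf 1}
\newcommand{\be}{\mathbf e}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ent}{Ent}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
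\numberwithin{equation}{section}

\title{Dynamical and static large deviations of reaction--diffusion lattice gases via the flux rate functional}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider lattice gases that combine rapid stirring with local reactions, such as the Glauber+Kawasaki model. Jona-Lasinio, Landim and Vares identified the dynamical rate functional of that model in 1993, but the lower bound for general paths has been known only when the macroscopic birth and death rates are concave. For the standard example of De Masi, Ferrari and Lebowitz this excludes the whole bistable regime.

We prove the full large-deviation principle without concavity. It holds jointly for densities, currents and reaction fluxes, in every dimension, for any finite number of species and for arbitrary finite-range reactions, which may be irreversible. The proof assigns a separate flux to each local pattern. The cost of such a flux is a difference of finite convex functionals, and this is enough to construct recovery sequences.

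For the Glauber+Kawasaki model with any positive local flip rate, in any dimension, we deduce the large-deviation principle for the stationary measures. We also show that these measures concentrate on stable constant profiles.
\end{abstract}

\section{Introduction}

This paper establishes large-deviation principles for stirred lattice gases with general local reactions. The model is the following.

\bigskip

Let $\A$ be a finite set of species, where a vacancy counts as a species, and let $\TT_N=(\ZZ/N\ZZ)^d$ with $d\ge1$. A configuration is an element $\eta\in\A^{\TT_N}$, and $\tau_x\eta:=\eta(x+\cdot)$. Fix a set $\Lambda\subset\ZZ^d$ of $n\geq1$ sites and a finite set $\R$ of reactions. A reaction $r$ consists of two patterns $r_-,r_+\in\A^\Lambda$ and a rate $\kappa_r>0$. The Markov process $(\eta_t)$ has two kinds of transitions:
\begin{itemize}
\item the contents of each bond $(x,x+\be_i)$ are exchanged at rate $N^2$;
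\item wherever $(\tau_x\eta)|_\Lambda=r_-$, this pattern is replaced by $r_+$ at rate $\kappa_r$.
\end{itemize}
Every translation-invariant reaction mechanism of finite range can be written in this way. We write $\PP_\eta$ for the law of the process started at $\eta$.

Let $\X$ be the set of profiles, that is, measurable maps from $\TT^d=\RR^d/\ZZ^d$ to the probability vectors on $\A$. With the weak-$*$ topology, $\X$ is a compact metrisable space. The empirical profile is $\rho^N_a(t,x):=\one\{\eta_t(\lfloor Nx\rfloor)=a\}$. As $N\to\infty$ it follows the reaction--diffusion system \cite{DFL,DN}
\begin{equation}\label{eq:hydro}
 \partial_t\rho=\Delta\rho+\sum_{r\in\R}\nu_r\,k_r(\rho),
 \qquad k_r(u):=\kappa_r\prod_{y\in\Lambda}u_{r_-(y)},
\end{equation}
where $\nu_{r,a}:=\#\{y:r_+(y)=a\}-\#\{y:r_-(y)=a\}$. We are interested in the probability of deviations from \eqref{eq:hydro}, both on a time interval $[0,T]$ and in the stationary state. All large-deviation principles below have speed $N^d$.

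\subsection{Large deviations of the densities}\label{ss:density}

The best-studied case is the \emph{Glauber+Kawasaki model}. Here $\A=\{0,1\}$, and the site $x$ flips at rate $c(\tau_x\eta)$, where $c$ is a strictly positive local function. For this model we identify $\rho$ with $\rho_1$. Equation \eqref{eq:hydro} becomes
\begin{equation}\label{eq:scalar}
 \partial_t\rho=\Delta\rho+F(\rho),\qquad F:=k_+-k_-.
\end{equation}
The birth rate $k_+(u)$ and the death rate $k_-(u)$ are the expectations of $(1-\eta(0))c(\eta)$ and $\eta(0)c(\eta)$ under the Bernoulli product measure of density $u$. Up to the normalisation of the diffusion constant, the rate functional found by Jona-Lasinio, Landim and Vares \cite{JLV} is
\begin{multline}\label{eq:JLV}
 \sup_{\phi}\Big\{\la\rho(T),\phi(T)\ra-\la\rho(0),\phi(0)\ra
 -\int\Big[\rho\,(\partial_t\phi+\Delta\phi)+\rho(1-\rho)|\nabla\phi|^2\Big]\\
 -\int\Big[k_+(\rho)(e^{\phi}-1)+k_-(\rho)(e^{-\phi}-1)\Big]\Big\}.
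\end{multline}
Here and below, an integral without a domain is taken over $\Omega_T:=[0,T]\times\TT^d$.

A change of measure gives the lower bound near smooth paths. To obtain a large-deviation principle, one must then approximate every path of finite cost by smooth paths of nearly the same cost. This has been done when $k_+$ and $k_-$ are concave \cite{BL,LT}, and the known result for the stationary measures \cite{FLT} rests on the same hypothesis.

Concavity is a serious restriction. The standard example of De Masi, Ferrari and Lebowitz \cite{DFL} has $d=1$, spins $\sigma_x=2\eta(x)-1$, and
\begin{equation}\label{eq:DFL}
 c=(1-\beta\sigma_0\sigma_1)(1-\beta\sigma_0\sigma_{-1}),\qquad 0\le\beta<1 .
\end{equation}
With $m=2u-1$ one finds $k_\pm=\frac12(1\mp m)(1\pm\beta m)^2$ and $F=(2\beta-1)m-\beta^2m^3$. Since $d^2k_\pm/dm^2=\beta(\beta-2\mp3\beta m)$, the rates are concave if and only if $\beta\le\frac12$. The model is bistable if and only if $\beta>\frac12$.

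\subsection{Large deviations of the fluxes}\label{ss:flux}

We follow the strategy that Peletier and Renger \cite{PR} used for fast-reaction limits of linear networks. They keep the flux through every edge of the network as a variable. The rate functional is then an explicit sum over edges, and the edges are coupled only through a linear continuity equation. Recovery sequences are built at this level, and the statement for densities follows by contraction. In our setting the edges are the pattern replacements $r_-\to r_+$.

The empirical flux of reaction $r$ is the measure $j^N_r:=N^{-d}\sum\delta_{(t,x/N)}$ on $\Omega_T$, where the sum runs over the times and sites at which $r$ occurs. To define the current, let $E=(E_{a,i})_{a\in\A,\,i\le d}$ be a field on $\Omega_T$, and set
\begin{align*}
 E^N_{a,i}(t,x)&:=\int_0^1\!\!\int_{[0,1]^d}E_{a,i}\Big(t,\frac{x+z+\sigma\be_i}{N}\Big)\,dz\,d\sigma,\\
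 [E]_{x,i}(t,\eta)&:=E^N_{\eta(x),i}(t,x)-E^N_{\eta(x+\be_i),i}(t,x).
\end{align*}
The empirical current is given by $\la J^N,E\ra:=N^{-d-1}\sum[E]_{x,i}(t,\eta_{t-})$, where the sum runs over all exchanges $(t,x,i)$.

Let $\T$ be the space of functions on $\Omega_T$ that are polynomials in $t$ and trigonometric polynomials in $x$. We regard $X^N:=(\rho^N,J^N,j^N)$ as an element of the Polish space
\[
 \Theta:=\DD([0,T];\X)\times(\T^{\A\times d})'\times\mathcal M_+(\Omega_T)^\R .
\]
The first factor carries the Skorokhod topology and the last the narrow topology. The middle factor is the algebraic dual with pointwise convergence, which is a copy of $\RR^{\mathbb N}$.

The continuity equation $\partial_t\rho+\dv J=\sum_r\nu_rj_r$ means that
\begin{equation}\label{eq:CE}
 \la\rho(T),\phi(T)\ra-\la\rho(0),\phi(0)\ra-\int\rho\cdot\partial_t\phi
 =\la J,\nabla\phi\ra+\sum_r\la j_r,\nu_r\cdot\phi\ra
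 \quad\text{for all }\phi\in\T^\A .
\end{equation}
We always write $G:=J+\nabla\rho$, where $\la\nabla\rho,E\ra:=-\sum_a\int\rho_a\dv E_a$. Let $s(j\mid k):=j\log(j/k)-j+k$, with $s(0\mid k)=k$ and $s(j\mid0)=\infty$ for $j>0$. The flux rate functional is
\begin{equation}\label{eq:J}
 \J(\rho,J,j):=\Phi(\rho,G,j):=\sum_{a\in\A}\int\frac{|G_a|^2}{4\rho_a}+\sum_{r\in\R}\int s\big(j_r\mid k_r(\rho)\big)
\end{equation}
if \eqref{eq:CE} holds, and $\J:=\infty$ otherwise. Here $0/0=0$, and $\Phi:=\infty$ unless $G\in L^2$, $\sum_aG_a=0$ and $j\in L^1$.

\subsection{Decomposition of the reaction cost}

Unlike the functional in \cite{PR}, $\J$ is not convex, so mollification may increase the cost. However, since each pattern has its own flux, each rate $k_r$ is a monomial. With $h(j,z):=j\log(j/z)$ we therefore have
\begin{equation}\label{eq:split}
 s\big(j\mid k_r(u)\big)=\sum_{y\in\Lambda}h\big(j,u_{r_-(y)}\big)-(n-1)\,j\log j-(1+\log\kappa_r)\,j+k_r(u).
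\end{equation}
The terms $h$ are jointly convex, and Jensen's inequality controls them. The next term is concave, and hence upper semicontinuous, which is the direction that a recovery sequence requires. The last two terms are continuous in $L^1$. Because the densities are bounded, all terms are separately integrable along any path of finite cost. This observation replaces the concavity of the rates.

\subsection{Main result: dynamical large deviations}

If some reactions are irreversible, a species that is absent initially may never appear. For $\gamma\in\X$, let $\A_0$ be the set of species that have positive mass under $\gamma$. Let $\A_{l+1}$ consist of $\A_l$ and all species that occur in $r_+$ for some $r\in\R$ with $r_-\in\A_l^\Lambda$. We call $\gamma$ \emph{generating} if $\bigcup_l\A_l=\A$. Write $\bar u$ for the uniform probability vector on $\A$.

\begin{theorem}[Flux large deviations]\label{th:flux}
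Suppose that $\rho^N(0)$ satisfies a large-deviation principle in $\X$ with rate $\I_0$. Suppose also that every $\gamma$ with $\I_0(\gamma)<\infty$ is generating or satisfies
\begin{equation}\label{eq:init}
 \lim_{\theta\downarrow0}\I_0\big((1-\theta)\gamma+\theta\bar u\big)=\I_0(\gamma).
\end{equation}
Then $X^N$ satisfies a large-deviation principle in $\Theta$ with good rate functional $\I_0(\rho(0))+\J(\rho,J,j)$. The same statement holds along any subsequence of $N$.
\end{theorem}

The theorem covers deterministic initial configurations that converge to a generating profile. By \eqref{eq:init}, it also covers product measures with a continuous, strictly positive profile. In the Glauber+Kawasaki model every profile is generating, so the second hypothesis is void.

In general that hypothesis cannot be dropped. The stirred contact process never leaves the empty configuration, although the path with uniform density $t/(2T)$ has finite cost.

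\begin{corollary}[Density large deviations]\label{cor:density}
Under the same assumptions, $\rho^N$ satisfies a large-deviation principle in $\DD([0,T];\X)$ with good rate functional $\I_0(\rho(0))+\I(\rho)$, where $\I(\rho):=\min_{J,j}\J(\rho,J,j)$. If $\I(\rho)<\infty$, then $\nabla\rho\in L^2(\Omega_T)$. For the Glauber+Kawasaki model, $\I$ equals \eqref{eq:JLV}.
\end{corollary}

\subsection{Main result: the stationary state}

The Glauber+Kawasaki model has a unique stationary measure $\mu_N$. We write $\I_{[t_0,t_1]}$ for the functional $\I$ on the interval $[t_0,t_1]$, and define the quasipotential and the set of equilibria by
\begin{align*}
 V(\gamma,\gamma')&:=\inf\big\{\I_{[0,T]}(\rho):\ T>0,\ \rho(0)=\gamma,\ \rho(T)=\gamma'\big\},\\
 \E&:=\{v\in\X:\ \Delta v+F(v)=0\}.
\end{align*}
Two equilibria $v,v'$ are \emph{equivalent} if $V(v,v')=V(v',v)=0$. A \emph{stable phase} is a constant profile $u$ at which $F$ changes sign from positive to negative.

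\begin{theorem}[Static large deviations]\label{th:static}
Consider the Glauber+Kawasaki model with any strictly positive local flip rate, in any dimension.
\begin{enumerate}[(i)]
\item The set $\E$ consists of finitely many equivalence classes $K_1,\dots,K_M$. The numbers $V_{il}:=V(K_i,K_l)$ are finite.
\item Let $W_i$ be the minimum of $\sum_{(l\to l')}V_{ll'}$ over the spanning trees on $\{1,\dots,M\}$ that are directed towards $i$. Under $\mu_N$, the empirical profile satisfies a large-deviation principle in $\X$ with rate functional
\[
 \W(\gamma):=\min_i\big[W_i+V(K_i,\gamma)\big]-\min_iW_i .
\]
\item Every zero of $\W$ is a stable phase.
\end{enumerate}
\end{theorem}

For example, take the rates \eqref{eq:DFL} with $\frac12<\beta<1$. By (iii) and spin-flip symmetry, the stationary law of the profile converges to $\frac12(\delta_{u_-}+\delta_{u_+})$, where $2u_\pm-1=\pm\sqrt{2\beta-1}/\beta$.

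\subsection{Related literature}

The method of superexponential estimates and tilted dynamics is due to Kipnis, Olla and Varadhan \cite{KOV}; see also \cite[Ch.~10]{KL}. It was extended to currents in \cite{BDGJL}, and applied to multi-species stirring without reactions in \cite{CRW}. Section~\ref{sec:upper}, Lemma~\ref{lem:driven} and the appendix adapt this method to our setting.

Jona-Lasinio, Landim and Vares \cite{JLV} treated the Glauber+Kawasaki model started from local equilibrium, with a lower bound for smooth paths. Bodineau and Lagouge \cite{BL} introduced the conservative and non-conservative currents for a one-dimensional system with reservoirs. They reached general paths when the birth and death rates are monotone and concave. Landim and Tsunoda \cite{LT} worked on the torus and removed monotonicity, but kept concavity. As far as we know, this is the weakest hypothesis under which the full principle was available. We also work on the torus and do not consider reservoirs.

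Farf\'an, Landim and Tsunoda \cite{FLT} proved the static principle in one dimension for concave rates, and studied the concentration of $\mu_N$ on stable profiles. Theorem~\ref{th:static} removes both restrictions and makes no assumption on $\E$. The formula for $\W$ is that of Freidlin and Wentzell \cite[Ch.~6]{FW}. The idea of identifying subsequential rate functionals through balance equations across cuts appears in the work of Puhalskii \cite{Puh}.

For well-mixed reaction networks, flux large deviations were proved in \cite{PaR}, and the difficulties caused by vanishing rates are analysed in \cite{AAPR}. Our recovery sequence is modelled on \cite[Sec.~4.2]{PR}, where densities and fluxes are convolved together and a little mass is then added. Here we also need \eqref{eq:split} to deal with the nonlinearity, and the added mass has to be produced by the dynamics.

\subsection{Overview}

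Section~\ref{sec:preliminaries} collects properties of the rate functional. Section~\ref{sec:upper} proves exponential tightness and the upper bound. Section~\ref{sec:lower} constructs the recovery sequence and completes the proof of Theorem~\ref{th:flux}. Section~\ref{sec:implications} derives Corollary~\ref{cor:density} and Theorem~\ref{th:static}. The appendix contains the replacement estimate.

\section{Preliminaries}\label{sec:preliminaries}

We record some elementary facts, an energy inequality, and the dual form of $\Phi$. The letter $C$ denotes constants that do not depend on $N$ or on the approximation parameters.

\subsection{Basic properties}

For $j,k\ge0$ and $z\in\RR$ we have
\begin{gather}
 jz\le s(j\mid k)+k(e^z-1),\label{eq:young}\\
 (\sqrt j-\sqrt k)^2\le s(j\mid k)\le (j-k)^2/k,\label{eq:quad}\\
 \min\Big\{\sum_rs(j_r\mid k_r):\ j_r\geq0,\ \sum_rj_r=j\Big\}=s\Big(j\Bigm|\sum_rk_r\Big).\label{eq:merge}
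\end{gather}

Let $P_t=e^{t\Delta}$ be the heat semigroup on $\TT^d$. If $G\in L^2$ and $j\in L^1$, then \eqref{eq:CE} reads
\begin{equation}\label{eq:heat}
 \partial_t\rho=\Delta\rho-\dv G+\sum_r\nu_rj_r .
\end{equation}
Each Fourier coefficient of $\rho$ then solves a linear ordinary differential equation. Hence $\rho\in C([0,T];\X)$, and $\rho$ is given by Duhamel's formula.

\subsection{An energy inequality}

The next estimate plays the part of the FIR inequality in \cite{PR}.

\begin{lemma}\label{lem:energy}
If $\J(\rho,J,j)<\infty$, then $\int|\nabla\rho|^2\le C\big(1+T+\J(\rho,J,j)\big)$.
\end{lemma}

\begin{proof}
Apply $P_\delta$ to \eqref{eq:heat} and test with $P_\delta\rho$. Since $0\le P_\delta\rho_a\le1$, we obtain
\[
 \|\nabla P_\delta\rho\|_{L^2}^2\le\tfrac12+\|G\|_{L^2}\|\nabla P_\delta\rho\|_{L^2}+C\sum_r\|j_r\|_{L^1}.
\]
We have $\|G\|^2_{L^2}\le4\J$, and \eqref{eq:young} gives $\|j_r\|_{L^1}\le\J+(e-1)\kappa_rT$. Now let $\delta\to0$.
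\end{proof}

\subsection{Dual formulation}

Write $\bar E:=\sum_b\rho_bE_b$, and define
\[
 \Ham(\rho;E,\zeta):=\int\Big[\sum_a\rho_a\dv E_a+\sum_a\rho_a|E_a-\bar E|^2+\sum_rk_r(\rho)(e^{\zeta_r}-1)\Big].
\]
Note that $\sum_a\rho_a|E_a-\bar E|^2=\frac12\sum_{a,b}\rho_a\rho_b|E_a-E_b|^2$.

\begin{lemma}\label{lem:dual}
For every $(\rho,J,j)\in\Theta$,
\[
 \Phi(\rho,G,j)=\sup\big\{\la J,E\ra+\la j,\zeta\ra-\Ham(\rho;E,\zeta):\ E\in\T^{\A\times d},\ \zeta\in C(\Omega_T)^\R\big\}.
\]
\end{lemma}

\begin{proof}
The supremum over $\zeta$ is the usual variational formula for relative entropy; see \cite[Sec.~2.4]{PR}. The terms involving $E$ are $\la G,E\ra-\sum_a\int\rho_a|E_a-\bar E|^2$. If their supremum is finite, then $|\la G,E\ra|\le C\|E\|_{L^2}$, so $G\in L^2$. For $G\in L^2$ we may optimise over $E\in L^2$ by density, and hence pointwise. Taking all $E_a$ equal shows that the supremum is infinite unless $\sum_aG_a=0$. It is also infinite unless $G_a=0$ on $\{\rho_a=0\}$. In the remaining case,
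\[
 \sum_aG_a\cdot E_a=\sum_aG_a\cdot(E_a-\bar E)\le\sum_a\frac{|G_a|^2}{4\rho_a}+\sum_a\rho_a|E_a-\bar E|^2,
\]
with equality at $E_a=G_a/(2\rho_a)$.
\end{proof}

\section{Compactness and the upper bound}\label{sec:upper}

All estimates in this section are uniform in the initial configuration.

\subsection{Martingales and the continuity equation}

For $E\in\T^{\A\times d}$ and $\zeta\in C(\Omega_T)^\R$, the random variable
\begin{equation}\label{eq:mart}
 \exp\Big(N^d\Big[\la J^N,E\ra+\la j^N,\zeta\ra-\int_0^TH^N_t\,dt\Big]\Big)
\end{equation}
is the final value of a martingale of mean one. Here, with $g_r(\eta):=\kappa_r\one\{\eta|_\Lambda=r_-\}$,
\[
 H^N_t:=N^{2-d}\sum_{x,i}\big(e^{[E]_{x,i}/N}-1\big)+N^{-d}\sum_{x,r}g_r(\tau_x\eta_t)\big(e^{\zeta_r(t,x/N)}-1\big).
\]
A Taylor expansion and a summation by parts give
\begin{equation}\label{eq:expand}
 N^{2-d}\sum_{x,i}\big(e^{[E]_{x,i}/N}-1\big)=\sum_a\la\rho^N_a(t),\dv E_a(t)\ra+\frac1{2N^d}\sum_{x,i}[E]_{x,i}^2+O(N^{-1}).
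\end{equation}
In particular, $H^N_t$ is bounded uniformly in $N$.

Let $A_\e\gamma(x):=\e^{-d}\int_{[0,\e]^d}\gamma(x+z)\,dz$. By \eqref{eq:expand} and the replacement estimate of Lemma~\ref{lem:replace}, for every $\delta>0$,
\begin{equation}\label{eq:replaceH}
 \lim_{\e\to0}\limsup_{N\to\infty}N^{-d}\log\sup_\eta\PP_\eta\Big(\Big|\int_0^TH^N_t\,dt-\Ham(A_\e\rho^N;E,\zeta)\Big|>\delta\Big)=-\infty .
\end{equation}

The discretisation $E^N$ was chosen so that an exchange alters $\la\rho^N,\phi\ra$ by exactly $N^{-d-1}[\nabla\phi]_{x,i}$. A reaction alters it by $N^{-d}(\nu_r\cdot\phi(t,x/N)+O(N^{-1}))$. Consequently
\begin{equation}\label{eq:CEN}
 X^N\text{ satisfies \eqref{eq:CE} up to an error of at most }C_\phi N^{-1}\textstyle\sum_rj^N_r(\Omega_T).
\end{equation}

\subsection{Exponential tightness}

\begin{lemma}\label{lem:tight}
The sequence $X^N$ is exponentially tight in $\Theta$, for any initial laws.
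\end{lemma}

\begin{proof}
The number of reactions is dominated by a Poisson variable of mean $CN^d$, which takes care of $j^N$. By \eqref{eq:mart}, $\PP(|\la J^N,E\ra|>L)\le2e^{-N^d(L-C_E)}$ for each $E$. Applying this to a countable basis, with thresholds $L$ that grow sufficiently fast, takes care of $J^N$.

Let $\phi$ be a vector of trigonometric polynomials and let $\lambda\in\RR$. By \eqref{eq:expand}, the process $\exp(N^d[\lambda\la\rho^N(t),\phi\ra-C_{|\lambda|,\phi}\,t])$ is a supermartingale for a suitable constant $C_{|\lambda|,\phi}$. For $\lambda>0$, Doob's inequality gives
\[
 \PP\Big(\sup_{t_0\le t\le t_0+\sigma}|\la\rho^N(t)-\rho^N(t_0),\phi\ra|>\delta\Big)\le2e^{-N^d(\lambda\delta-C_{\lambda,\phi}\sigma)} .
\]
We sum over a grid of values of $t_0$, and let $N\to\infty$, $\sigma\to0$ and $\lambda\to\infty$ in this order. This controls the modulus of continuity of $\rho^N$ superexponentially. Since $\X$ is compact, $\rho^N$ is exponentially tight \cite[Th.~4.1]{FK}.
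\end{proof}

\subsection{The local upper bound}

\begin{proposition}[Upper bound]\label{prop:upper}
For every $X\in\Theta$,
\[
 \inf_{U\ni X\text{ open}}\ \limsup_{N\to\infty}N^{-d}\log\sup_\eta\PP_\eta(X^N\in U)\le-\J(X).
\]
\end{proposition}

\begin{proof}
Write $X=(\rho,J,j)$. Both sides of \eqref{eq:CE} are continuous on $\Theta$. If $X$ violates \eqref{eq:CE}, then by \eqref{eq:CEN} some neighbourhood of $X$ has probability zero for large $N$.

Otherwise, fix $E$, $\zeta$ and $\delta>0$. Since $A_\e\rho\to\rho$ in $L^1$, we can choose $\e$ so small that $|\Ham(A_\e\rho;E,\zeta)-\Ham(\rho;E,\zeta)|<\delta$ and that the probability in \eqref{eq:replaceH} is eventually below $e^{-N^d/\delta}$. The map $(\rho',J',j')\mapsto\la J',E\ra+\la j',\zeta\ra-\Ham(A_\e\rho';E,\zeta)$ is continuous. Let $U$ be the set where it is within $\delta$ of its value at $X$. Markov's inequality for \eqref{eq:mart} gives
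\[
 \PP_\eta(X^N\in U)\le e^{-N^d/\delta}+\exp\Big(-N^d\big[\la J,E\ra+\la j,\zeta\ra-\Ham(\rho;E,\zeta)-3\delta\big]\Big).
\]
Let $\delta\to0$ and apply Lemma~\ref{lem:dual}.
\end{proof}

\section{The lower bound}\label{sec:lower}

The lower bound is stated in the following proposition.

\begin{proposition}[Lower bound]\label{prop:lower}
Let $X=(\rho,J,j)\in\Theta$, with $\rho(0)$ generating, and let $\eta^N$ be configurations whose profiles converge to $\rho(0)$. Then for every open $U\ni X$,
\[
 \liminf_{N\to\infty}N^{-d}\log\PP_{\eta^N}(X^N\in U)\ge-\J(X).
\]
\end{proposition}

\begin{proof}
We may assume that $\J(X)<\infty$. Lemma~\ref{lem:driven} below proves the bound for a class of driven paths. By Lemma~\ref{lem:recovery}, $U$ contains driven paths that start at $\rho(0)$ and whose cost exceeds $\J(X)$ by an arbitrarily small amount.
\end{proof}

\subsection{Driven paths}

We call a function on $\Omega_T$ \emph{piecewise continuous} if it is uniformly continuous on each slab $(t_l,t_{l+1})\times\TT^d$ of a finite partition of $[0,T]$. A \emph{drive} is a pair of piecewise continuous fields $E=(E_{a,i})$ and $w=(w_r)$ with $w_r\ge0$. An element of $\Theta$ is \emph{driven} by $(E,w)$ if it satisfies \eqref{eq:CE} and
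\begin{equation}\label{eq:driven}
 G_a=2\rho_a(E_a-\bar E),\qquad j_r=w_r\,k_r(\rho).
\end{equation}

\begin{lemma}\label{lem:driven}
For each drive and each $\gamma\in\X$ there is exactly one driven path $X$ with $\rho(0)=\gamma$. The conclusion of Proposition~\ref{prop:lower} holds for this $X$.
\end{lemma}

\begin{proof}
The right-hand sides in \eqref{eq:driven} are Lipschitz in $\rho$. By Duhamel's formula, the difference $f$ of two driven densities that start at $\gamma$ satisfies
\[
 \|f(t)\|_{L^2}\le C\int_0^t\big(1+(t-t')^{-1/2}\big)\|f(t')\|_{L^2}\,dt' .
\]
Hence $f=0$, which proves uniqueness.

Take any configurations $\eta^N$ whose profiles converge to $\gamma$. Let $\QQ_N$ be the law of the process started at $\eta^N$, with exchange rates multiplied by $e^{[E]_{x,i}/N}$ and reaction rates multiplied by $w_r(t,x/N)$. The sum over all transitions of $\text{rate}\times(\text{factor}-1)^2$ is at most $CN^d$. Therefore $d\QQ_N/d\PP_{\eta^N}$ has second moment at most $e^{CN^d}$. By the Cauchy--Schwarz inequality, Lemmas~\ref{lem:tight} and~\ref{lem:replace} remain valid under $\QQ_N$.

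Let $E'\in\T^{\A\times d}$ and $\zeta\in C(\Omega_T)$. Under $\QQ_N$, the variables $\la J^N,E'\ra$ and $\la j^N_r,\zeta\ra$ differ from their compensators by martingales of variance $O(N^{-d})$. These compensators are, respectively,
\begin{gather*}
 \sum_a\int\rho_a^N\dv E'_a+\int_0^TN^{-d}\sum_{x,i}[E']_{x,i}[E]_{x,i}\,dt+O(N^{-1}),\\
 \int_0^TN^{-d}\sum_x(\zeta w_r)(t,x/N)\,g_r(\tau_x\eta_t)\,dt .
\end{gather*}
We apply Lemma~\ref{lem:replace}, pass to a limit point of the laws of $X^N$, and let $\e\to0$. Since
\[
 \sum_{a,b}\rho_a\rho_b(E'_a-E'_b)\cdot(E_a-E_b)=2\sum_a\rho_aE'_a\cdot(E_a-\bar E),
\]
the limit law is concentrated on solutions of \eqref{eq:driven}. By \eqref{eq:CEN} these also satisfy \eqref{eq:CE}. Thus the driven path $X$ exists, and $X^N\to X$ in $\QQ_N$-probability.

Next, $N^{-d}\Ent(\QQ_N\mid\PP_{\eta^N})$ is the $\QQ_N$-expectation of the uniformly bounded variable
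\[
 \int_0^T\Big[N^{2-d}\sum_{x,i}s\big(e^{[E]_{x,i}/N}\mid1\big)+N^{-d}\sum_{x,r}g_r(\tau_x\eta_t)\,s\big(w_r(t,x/N)\mid1\big)\Big]dt .
\]
We have $s(e^z\mid1)=z^2/2+O(z^3)$. By Lemma~\ref{lem:replace} again, the expectation converges to
\[
 \int\Big[\sum_a\rho_a|E_a-\bar E|^2+\sum_rk_r(\rho)\,s(w_r\mid1)\Big]=\J(X).
\]
The result follows from $\QQ_N(X^N\in U)\to1$ and the entropy inequality
\[
 -\QQ_N(X^N\in U)\log\PP_{\eta^N}(X^N\in U)\le\Ent(\QQ_N\mid\PP_{\eta^N})+\log2 .\qedhere
\]
\end{proof}

The drive $E=0$, $w=1$ gives the unique $\X$-valued solution of \eqref{eq:hydro}. This is the only path of zero cost that starts at $\gamma$. By parabolic regularity it is smooth for $t>0$, and for each $\delta>0$ its derivatives on $\{t\ge\delta\}$ are bounded independently of $\gamma$.

\subsection{Recovery sequence}

We need two ingredients. The first controls the cost under convolution and under the addition of mass.

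\begin{lemma}[Upper semicontinuity under convolution]\label{lem:key}
Let $\Phi(\rho,G,j)<\infty$, and let $\delta_m\ge0$ and $\theta_m\in[0,1)$ tend to zero. Set
\[
 G^m:=(1-\theta_m)P_{\delta_m}G,\qquad j^m:=(1-\theta_m)P_{\delta_m}j .
\]
Let $\rho^m$ be $\X$-valued paths with $\rho^m_a\ge(1-\theta_m)P_{\delta_m}\rho_a$ for all $a$. Then
\[
 \limsup_{m\to\infty}\Phi(\rho^m,G^m,j^m)\le\Phi(\rho,G,j).
\]
\end{lemma}

\begin{proof}
The components of $\rho^m-(1-\theta_m)P_{\delta_m}\rho$ are non-negative and sum to $\theta_m$. Hence $\rho^m\to\rho$ in $L^1$. We also have $j^m\to j$ in $L^1$.

We first check that all terms in \eqref{eq:split} are integrable. Write
\[
 s\big(j_r\mid k_r(\rho)\big)=\big[j_r\log j_r-(1+\log\kappa_r)j_r\big]+\sum_{y\in\Lambda}j_r\log\frac1{\rho_{r_-(y)}}+k_r(\rho).
\]
The bracket is bounded below, and the other terms are non-negative because $\rho_a\le1$. So each of them is integrable. It follows that $j_r\log j_r$ and all $h(j_r,\rho_{r_-(y)})$ are integrable.

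The functions $(G,z)\mapsto|G|^2/z$ and $(j,z)\mapsto h(j,z)$ are jointly convex, lower semicontinuous, homogeneous of degree one, and non-increasing in $z$. Jensen's inequality for the heat kernel therefore gives
\[
 \int\frac{|G^m_a|^2}{\rho^m_a}\le(1-\theta_m)\int\frac{|G_a|^2}{\rho_a},
 \qquad
 \int h\big(j^m_r,\rho^m_{r_-(y)}\big)\le(1-\theta_m)\int h\big(j_r,\rho_{r_-(y)}\big).
\]
Fatou's lemma gives
\[
 \limsup_{m\to\infty}\Big(-(n-1)\int j^m_r\log j^m_r\Big)\le-(n-1)\int j_r\log j_r .
\]
Finally, $\int j_r^m\to\int j_r$ and $\int k_r(\rho^m)\to\int k_r(\rho)$. Adding these statements according to \eqref{eq:split} proves the lemma.
\end{proof}

The initial profile is prescribed, so we are not free to convolve it or to add mass to it. The second ingredient shows that the free dynamics performs both operations, at no cost. Let $K:=1+n\sum_r\kappa_r$.

\begin{lemma}[Initial layer]\label{lem:layer}
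Let $\gamma$ be generating, and let $\hat\rho$ solve \eqref{eq:hydro} with $\hat\rho(0)=\gamma$. For $\delta>0$ set $\theta:=1-e^{-2K\delta}$. Then
\[
 \hat\rho(\delta)=(1-\theta)P_\delta\gamma+\theta\gamma^\delta,
\]
where $\gamma^\delta\in\X$ is smooth and all its components are strictly positive.
\end{lemma}

\begin{proof}
If $\nu_{r,a}<0$, then $a$ occurs in $r_-$, and so $k_r(u)\le\kappa_ru_a$. Hence $Ku_a+\sum_r\nu_{r,a}k_r(u)\ge\sum_r\nu_{r,a}^+k_r(u)$. Duhamel's formula now gives
\[
 \hat\rho_a(t)\ge e^{-Kt}P_t\gamma_a+\sum_r\nu_{r,a}^+\int_0^te^{-K(t-t')}P_{t-t'}\,k_r(\hat\rho(t'))\,dt' .
\]
For $a\in\A_0$ the first term is strictly positive when $t>0$. For $a\in\A_{l+1}\setminus\A_l$ there is a reaction with $r_-\in\A_l^\Lambda$ and $\nu_{r,a}>0$. By induction on $l$, all components of $\hat\rho(t)$ are therefore strictly positive for $t>0$.

The same inequality shows that
\[
 \theta\gamma^\delta:=\hat\rho(\delta)-e^{-2K\delta}P_\delta\gamma\ge(1-e^{-K\delta})\hat\rho(\delta)>0 .
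\]
This function is smooth, and its components sum to $\theta$.
\end{proof}

\begin{lemma}[Recovery sequence]\label{lem:recovery}
Let $X=(\rho,J,j)$ have finite cost, and let $\gamma=\rho(0)$ be generating. Then there are driven paths $X^m\to X$ that start at $\gamma$ and satisfy $\limsup_m\J(X^m)\le\J(X)$.
\end{lemma}

\begin{proof}
We approximate in two steps, which are then combined by a diagonal argument.

\paragraph{Step 1: convolution in space.}
Take $\hat\rho$, $\theta$ and $\gamma^\delta$ from Lemma~\ref{lem:layer}. On $[0,\delta]$ let $\rho^\delta:=\hat\rho$, $G^\delta:=0$ and $j^\delta:=k(\hat\rho)$. For $0<t\le T-\delta$ let
\begin{align*}
 \rho^\delta(\delta+t)&:=(1-\theta)P_\delta\rho(t)+\theta P_t\gamma^\delta,\\
 (G^\delta,j^\delta)(\delta+t)&:=(1-\theta)\big(P_\delta G(t),P_\delta j(t)\big).
\end{align*}
By Lemma~\ref{lem:layer} the two pieces of $\rho^\delta$ match at time $\delta$. Both pieces solve the linear equation \eqref{eq:heat}, so $X^\delta:=(\rho^\delta,G^\delta-\nabla\rho^\delta,j^\delta)$ satisfies \eqref{eq:CE}.

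As $\delta\to0$, we have $\rho^\delta\to\rho$ in $C([0,T];\X)$, $G^\delta\to G$ in $L^2$, and $j^\delta\to j$ in $L^1$. Hence $X^\delta\to X$. The first piece has zero cost. Extending the second piece to all $t\le T$ can only increase its cost, and so Lemma~\ref{lem:key} gives $\limsup_{\delta\to0}\J(X^\delta)\le\J(X)$.

\paragraph{Step 2: averaging in time.}
Fix $\delta$, and leave the path unchanged on $[0,\delta]$. On $[\delta,T]$ all components of $\rho^\delta$ are at least $\theta\min_{a,x}\gamma^\delta_a(x)>0$. Moreover, $G^\delta\in L^2(\delta,T;C^1)$ and $j^\delta\in L^1(\delta,T;C^1)$.

Divide $[\delta,T]$ into $m$ equal intervals, and replace $G^\delta$ and $j^\delta$ by their time averages $G^{\delta,m}$ and $j^{\delta,m}$ on each interval. These averages converge in the two spaces above as $m\to\infty$. Let $\rho^{\delta,m}$ be the corresponding solution of \eqref{eq:heat} with value $\hat\rho(\delta)$ at time $\delta$. By Duhamel's formula it is continuous and converges uniformly to $\rho^\delta$, so it is bounded away from zero for large $m$. Its components sum to one, because $\sum_aG_a^{\delta,m}=0$ and $\sum_a\nu_{r,a}=0$. The resulting path is therefore driven, with
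\[
 E_a=\frac{G^{\delta,m}_a}{2\rho^{\delta,m}_a},\qquad w_r=\frac{j^{\delta,m}_r}{k_r(\rho^{\delta,m})}\qquad\text{on }[\delta,T].
\]
By Jensen's inequality, averaging does not increase $\int j_r\log j_r$. All other terms of the cost converge, since $1/\rho_a^{\delta,m}$ and $\log k_r(\rho^{\delta,m})$ converge uniformly on $[\delta,T]\times\TT^d$. Hence $X^{\delta,m}\to X^\delta$ and $\limsup_m\J(X^{\delta,m})\le\J(X^\delta)$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:flux}}

Let $X=(\rho,J,j)\in\Theta$ and $\gamma=\rho(0)$. We condition on the initial configuration and use Proposition~\ref{prop:upper}, the upper bound for $\rho^N(0)$, and the lower semicontinuity of $\I_0$. This gives
\begin{equation}\label{eq:locup}
 \inf_{U\ni X}\limsup_{N\to\infty}N^{-d}\log\PP(X^N\in U)\le-\I_0(\gamma)-\J(X).
\end{equation}
We claim that, for every open $U\ni X$,
\begin{equation}\label{eq:loclow}
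 \liminf_{N\to\infty}N^{-d}\log\PP(X^N\in U)\ge-\I_0(\gamma)-\J(X).
\end{equation}
We may assume that the right-hand side is finite.

Suppose first that $\gamma$ is generating. Choose balls $B_N$ around $\gamma$ whose radii tend to zero so slowly that $\liminf_NN^{-d}\log\PP(\rho^N(0)\in B_N)\ge-\I_0(\gamma)$. Among the configurations with profile in $B_N$, let $\eta^N$ minimise $\PP_\eta(X^N\in U)$. Proposition~\ref{prop:lower} for this sequence gives \eqref{eq:loclow}.

If $\gamma$ is not generating, set $X^\theta:=((1-\theta)\rho+\theta\bar u,(1-\theta)J,(1-\theta)j)$. This path satisfies \eqref{eq:CE}, starts at a generating profile, and lies in $U$ for small $\theta$. We apply \eqref{eq:loclow} to $X^\theta$ and let $\theta\to0$, using \eqref{eq:init} and Lemma~\ref{lem:key} with $\delta_m=0$.

The matching bounds \eqref{eq:locup} and \eqref{eq:loclow} imply that the rate functional is lower semicontinuous and that the weak large-deviation principle holds \cite[Th.~4.1.11]{DZ}. By Lemma~\ref{lem:tight} the principle is full and the rate functional is good \cite[Lem.~1.2.18]{DZ}. Every step applies equally along a subsequence.\qed

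\section{Implications for the densities and the stationary state}\label{sec:implications}

We first contract to the densities, and then prove the three parts of Theorem~\ref{th:static} in turn.

\subsection{Density large deviations}

\begin{proof}[Proof of Corollary~\ref{cor:density}]
The large-deviation principle follows by contraction, and the gradient bound is Lemma~\ref{lem:energy}.

Fix $\rho$. The functional $\Phi(\rho,\cdot,\cdot)$ is convex, and its sublevel sets are weakly compact in $L^2\times L^1$. For a linear form $\ell$ on $\T^\A$, let $\Psi(\ell)$ be the minimum of $\Phi(\rho,G,j)$ subject to
\[
 \ell(\phi)=\la G,\nabla\phi\ra+\sum_r\la j_r,\nu_r\cdot\phi\ra\qquad\text{for all }\phi\in\T^\A.
\]
Then $\Psi$ is convex and has compact sublevel sets for pointwise convergence, so it equals its biconjugate. Pointwise maximisation gives
\[
 \Psi^*(\phi)=\int\Big[\tfrac12\sum_{a,b}\rho_a\rho_b|\nabla\phi_a-\nabla\phi_b|^2+\sum_rk_r(\rho)(e^{\nu_r\cdot\phi}-1)\Big].
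\]
By \eqref{eq:CE}, $\I(\rho)=\Psi(\ell)=\sup_\phi[\ell(\phi)-\Psi^*(\phi)]$ for
\[
 \ell(\phi)=\la\rho(T),\phi(T)\ra-\la\rho(0),\phi(0)\ra-\int\rho\cdot(\partial_t\phi+\Delta\phi).
\]
For the Glauber+Kawasaki model, $\ell(\phi)-\Psi^*(\phi)$ depends only on $\phi_1-\phi_0$, and the supremum is \eqref{eq:JLV}.
\end{proof}

For the rest of this section we consider the Glauber+Kawasaki model. The rates $k_\pm$ are polynomials with
\begin{equation}\label{eq:kpm}
 k_+(u)\ge(1-u)\min c,\qquad k_-(u)\ge u\min c,\qquad F(0)>0>F(1).
\end{equation}
By \eqref{eq:merge}, $\I(\rho)$ is the minimum of
\begin{equation}\label{eq:twoflux}
 \int\Big[\frac{|G|^2}{4\rho(1-\rho)}+\sum_\pm s\big(j_\pm\mid k_\pm(\rho)\big)\Big]
 \quad\text{subject to}\quad\partial_t\rho=\Delta\rho-\dv G+j_+-j_- .
\end{equation}
In particular $\I$ is additive over time intervals, and $V$ satisfies the triangle inequality.

We shall often use that $\I$ has compact sublevel sets in $C([0,T];\X)$, with the initial point left free. To see this, take configurations $\eta^{N,l}$ whose profiles converge to the $l$-th element of a dense sequence in $\X$. The initial laws $\sum_{l\geq1}2^{-l}\delta_{\eta^{N,l}}$ have rate $\I_0\equiv0$, so $\I$ is good by Corollary~\ref{cor:density}.

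\subsection{The set of equilibria}

We use two facts about semianalytic subsets of a Euclidean space \cite[Cor.~2.7 and Th.~6.10]{BM}. Such a set is locally connected, and its connected components are semianalytic. If it is compact and connected, then any two of its points are joined by a rectifiable arc inside the set.

\begin{proof}[Proof of Theorem~\ref{th:static}(i)]
The set $\E$ contains the zeros of $F$ in $[0,1]$, and by elliptic regularity it is compact in $C^{2,1/2}(\TT^d)$. The topology of that space therefore agrees on $\E$ with the topology of $\X$. By \eqref{eq:kpm} and the maximum principle, there is $b>0$ such that all equilibria take values in $[2b,1-2b]$.

Consider a path with values in $[b,1-b]$ and with bounded residual $f:=\partial_t\rho-\Delta\rho-F(\rho)$. In \eqref{eq:twoflux} we may take $G=0$ and $j_\pm=k_\pm(\rho)+f^\pm$. By \eqref{eq:quad},
\begin{equation}\label{eq:residual}
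 \I(\rho)\le C\int|\partial_t\rho-\Delta\rho-F(\rho)|^2,
\end{equation}
with $C$ independent of $T$. Linear interpolation now shows that $V$ is finite on $\E\times\E$.

Let $v\in\E$. Since $F$ is a polynomial, the map $\gamma\mapsto\Delta\gamma+F(\gamma)$ is real analytic from $C^{2,1/2}$ to $C^{0,1/2}$, and its derivative is Fredholm. By the Lyapunov--Schmidt reduction, a neighbourhood of $v$ in $\E$ is the image under an analytic map of $Z\cap\bar B$. Here $Z$ is a finite-dimensional real analytic set, and $\bar B$ is a small closed ball whose centre corresponds to $v$.

By the two facts above, every $v'\in\E$ close to $v$ is joined to $v$ by an arc $(v_\sigma)_{\sigma\in[0,1]}$ in $\E$ that is Lipschitz in $C^{2,1/2}$. By \eqref{eq:residual}, the path $t\mapsto v_{t/T}$ and its reversal cost at most $C/T$. Letting $T\to\infty$ shows that $v$ and $v'$ are equivalent. Thus the equivalence classes are open in the compact set $\E$. There are therefore finitely many of them, and each is compact.
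\end{proof}

Equation \eqref{eq:scalar} is the $L^2$-gradient flow of
\[
 \F(\gamma):=\int_{\TT^d}\Big[\tfrac12|\nabla\gamma|^2-\int_0^{\gamma}F(u)\,du\Big]dx .
\]
Its orbits are precompact in $C^2$ for $t\ge1$. By LaSalle's principle, all their limit points as $t\to\infty$ lie in $\E$. Moreover, $\F$ is constant along the arcs $v_\sigma$, since these consist of critical points. Hence $\F$ takes finitely many values on $\E$.

\subsection{Paths near and away from the equilibria}

\begin{lemma}\label{lem:avoid}
Let $O\supset\E$ be open in $\X$. There are $L\in\mathbb N$ and $\alpha>0$ such that $\I_{[0,L]}(\rho)\ge\alpha$ whenever $\rho(0),\rho(1),\dots,\rho(L)\notin O$. Consequently, a path of finite total cost on a half-line converges to an equilibrium along some unbounded sequence of integer times.
\end{lemma}

\begin{proof}
Otherwise, for each $L$ there is such a path of cost at most $1/L$. By compactness of sublevel sets and a diagonal argument, we obtain a solution of \eqref{eq:scalar} that lies outside $O$ at all integer times. This contradicts LaSalle's principle. The second statement follows by shrinking $O$ to $\E$.
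\end{proof}

\begin{lemma}\label{lem:connect}
Let $v\in\E$, and let $\gamma_m\to v$ in $\X$.
\begin{enumerate}[(i)]
\item $V(\gamma_m,v)\to0$.
\item If $\rho^m(0)=\gamma_m$ and $\I_{[0,1]}(\rho^m)\to0$, then $V(v,\rho^m(1))\to0$.
\item $\liminf_mV(\gamma_m,v')\ge V(v,v')$ for every $v'\in\E$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (i) and (ii) together. For (i), let $\rho^m$ be the solution of \eqref{eq:scalar} that starts at $\gamma_m$, and set $\chi(t):=1-t$. For (ii), set $\chi(t):=t$. In both cases let $(G^m,j^m_\pm)$ be optimal in \eqref{eq:twoflux} on $[0,1]$.

Every limit point of $\rho^m$ has zero cost and starts at $v$, so $\rho^m\to v$ in $C([0,1];\X)$. By Lemma~\ref{lem:energy} the convergence also holds in $L^2(\Omega_1)$. By \eqref{eq:quad}, $j^m_\pm\to k_\pm(v)$ in measure. Define
\begin{gather*}
 \tilde\rho^m:=\chi\rho^m+(1-\chi)v,\qquad\tilde G^m:=\chi G^m,\\
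 \tilde\jmath^{\,m}_\pm:=\chi j^m_\pm+(1-\chi)k_\pm(v)+\big(\chi'\,(\rho^m-v)\big)^\pm .
\end{gather*}
Since $\Delta v=-F(v)$, this triple satisfies the constraint in \eqref{eq:twoflux}. It has the required endpoints, so it remains to show that its cost tends to zero.

The diffusive part of the cost is at most $\I_{[0,1]}(\rho^m)$, because $\tilde\rho^m(1-\tilde\rho^m)\ge\chi\rho^m(1-\rho^m)$. The reaction integrands $s(\tilde\jmath^{\,m}_\pm\mid k_\pm(\tilde\rho^m))$ tend to zero in measure, and we show that they are uniformly integrable. Inequality \eqref{eq:young}, with reference value $1$ and $z=\frac12\log(1/k)$, gives
\[
 s(j\mid k)=s(j\mid1)+j\log(1/k)+k-1\le3s(j\mid1)+2k^{-1/2}+k .
\]
We have $k_\pm(\tilde\rho^m)\ge(1-\chi)/C$ by \eqref{eq:kpm}, and $\tilde\jmath^{\,m}_\pm\le j^m_\pm+C$. Also $s(j\mid1)\le2s(j\mid k)+C$ for $k$ in a bounded set. Therefore
\[
 s\big(\tilde\jmath^{\,m}_\pm\mid k_\pm(\tilde\rho^m)\big)\le C\Big(1+(1-\chi)^{-1/2}+s\big(j^m_\pm\mid k_\pm(\rho^m)\big)\Big).
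\]
The right-hand side converges in $L^1$. This proves (i) and (ii).

For (iii), we may assume that $V(\gamma_m,v')$ converges to a finite limit $q$. Choose paths $\rho^m$ on $[0,\infty)$ that start at $\gamma_m$, are eventually equal to $v'$, and have total cost tending to $q$. Along a subsequence, $\rho^m$ converges locally uniformly to a path $\rho$ with $\rho(0)=v$, and $\I_{[t,t+1]}(\rho^m)\to q_t$ for every integer $t\geq0$. Then $\I_{[t,t+1]}(\rho)\le q_t$ and $\sum_tq_t\le q$.

By Lemma~\ref{lem:avoid} there are integers $t_p\to\infty$ such that $\rho(t_p)\to v''\in\E$. Choose $m_p\to\infty$ so fast that
\[
 \rho^{m_p}(t_p)\to v''\qquad\text{and}\qquad\sum_{t\le t_p}\big|\I_{[t,t+1]}(\rho^{m_p})-q_t\big|\to0 .
\]
In particular $\I_{[t_p,t_p+1]}(\rho^{m_p})\to0$. By the triangle inequality,
\[
 V(v,v')\le\I_{[0,t_p]}(\rho)+V\big(\rho(t_p),v''\big)+V\big(v'',\rho^{m_p}(t_p+1)\big)+\I_{[t_p+1,\infty)}(\rho^{m_p}).
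\]
The two middle terms tend to zero by (i) and (ii). The sum of the other two is at most $q+o(1)$.
\end{proof}

\subsection{Large deviations of the stationary measures}

\begin{proof}[Proof of Theorem~\ref{th:static}(ii)]
Since $\X$ is compact, every subsequence has a further subsequence along which the stationary profile satisfies a large-deviation principle \cite[Lem.~4.1.23]{DZ}. Let $S$ be its rate functional. It suffices to show that $S=\W$. By Corollary~\ref{cor:density}, along this subsequence the stationary process has rate functional $S(\rho(0))+\I_{[0,T]}(\rho)$, for every $T$.

\paragraph{Step 1: reduction to the equilibria.}
Stationarity and the contraction principle give
\begin{equation}\label{eq:fixed}
 S(\gamma)=\min\big\{S(\rho(0))+\I_{[0,T]}(\rho):\ \rho(T)=\gamma\big\}.
\end{equation}
Hence $S(\gamma)\le S(\gamma')+V(\gamma',\gamma)$ for all $\gamma,\gamma'$. In particular, $S$ has a constant value $S_i$ on each class $K_i$.

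Let $S(\gamma)<\infty$. Concatenating minimisers of \eqref{eq:fixed} with $T=1$ gives a path on $(-\infty,0]$ that ends at $\gamma$ and satisfies
\[
 S(\gamma)=S(\rho(-t))+\I_{[-t,0]}(\rho)\qquad\text{for all }t\in\mathbb N.
\]
Its total cost is finite. By Lemma~\ref{lem:avoid}, $\rho(-t_p)\to v\in K_i$ for some $i$ and some integers $t_p\to\infty$. Lemma~\ref{lem:connect}(ii) gives $V(v,\gamma)\le\I_{[-t_p,0]}(\rho)+o(1)$. Since $S$ is lower semicontinuous, $S(\gamma)\ge S_i+V(v,\gamma)$. We conclude that
\begin{equation}\label{eq:Smin}
 S(\gamma)=\min_i\big[S_i+V(K_i,\gamma)\big]\qquad\text{for all }\gamma\in\X.
\end{equation}
It follows that $\min_iS_i=0$. Since all $V_{il}$ are finite, all $S_i$ are finite.

\paragraph{Step 2: balance across cuts.}
We show that, for every non-empty proper subset $Y\subset\{1,\dots,M\}$,
\begin{equation}\label{eq:cut}
 \min_{i\in Y,\,l\notin Y}(S_i+V_{il})=\min_{i\in Y,\,l\notin Y}(S_l+V_{li}).
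\end{equation}
Denote the left-hand side by $q_{\rm out}$ and the right-hand side by $q_{\rm in}$, and fix $\delta>0$.

Suppose that $\gamma_m\to v\in K_i$ and $\gamma'_m\to v'\in K_l$. Then $V(\gamma'_m,\gamma_m)\ge V(\gamma'_m,v)-V(\gamma_m,v)$, so Lemma~\ref{lem:connect} gives $\liminf_mV(\gamma'_m,\gamma_m)\ge V_{li}$. By compactness and the lower semicontinuity of $S$, there are therefore open sets $O\supset\bigcup_{i\in Y}K_i$ and $O'\supset\bigcup_{l\notin Y}K_l$, with disjoint closures, such that
\begin{equation}\label{eq:nbhd}
 S(\gamma')+V(\gamma',\gamma)\ge q_{\rm in}-\delta\qquad\text{for all }\gamma'\in\overline{O'},\ \gamma\in\overline O .
\end{equation}

Observe the stationary process at integer times. We say that an \emph{outward crossing} starts at time $t$ if $\rho^N(t)\in O$ and the next visit to $O\cup O'$ lies in $O'$. Inward crossings are defined by exchanging $O$ and $O'$. Let $p_N$ and $p'_N$ be the probabilities that an outward, respectively inward, crossing starts at time $0$. The two kinds of crossing alternate, so stationarity gives $L|p_N-p'_N|\le1$ for every $L$. Hence $p_N=p'_N$.

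Take $i,l$ that attain $q_{\rm out}$, and a path from $K_i$ to $K_l$ of cost at most $V_{il}+\delta$. By waiting at its endpoint we may assume that its duration is an integer $L$. Since $\PP(\rho^N(0)\in O,\,\rho^N(L)\in O')\le Lp_N$, the lower bound gives
\[
 \liminf_NN^{-d}\log p_N\ge-q_{\rm out}-\delta .
\]
On the other hand, for every $L'\in\mathbb N$,
\[
 p'_N\le\sum_{t=1}^{L'}\PP\big(\rho^N(0)\in\overline{O'},\ \rho^N(t)\in\overline O\big)+\PP\big(\rho^N(1),\dots,\rho^N(L')\notin O\cup O'\big).
\]
The upper bound applies to these events, because evaluation at a fixed time is continuous at every continuous path. By \eqref{eq:nbhd}, each term in the sum has exponential rate at least $q_{\rm in}-\delta$. By Lemma~\ref{lem:avoid}, so does the last term if $L'$ is large. Hence $q_{\rm out}+\delta\ge q_{\rm in}-\delta$. Letting $\delta\to0$ and exchanging $Y$ with its complement proves \eqref{eq:cut}.

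\paragraph{Step 3: solution of the balance equations.}
Consider the Markov chain on $\{1,\dots,M\}$ with rates $e^{-\lambda V_{il}}$. By the Markov chain tree theorem \cite[Ch.~6]{FW}, its stationary weights are proportional to $e^{-\lambda(W_i+o(1))}$ as $\lambda\to\infty$. Its stationary flux is balanced across every cut. Hence the numbers $W_i$ also satisfy \eqref{eq:cut}.

Let $Y$ be the set of indices at which $S_i-W_i$ attains its maximum $\bar q$, and suppose that $Y$ is a proper subset. Replacing $W$ by $S$ then changes the left-hand side of \eqref{eq:cut} by exactly $\bar q$, and the right-hand side by strictly less than $\bar q$. This is impossible. Therefore $S_i-W_i$ does not depend on $i$, and $S_i=W_i-\min_lW_l$. By \eqref{eq:Smin}, $S=\W$.
\end{proof}

\subsection{Concentration on the stable phases}

\begin{proof}[Proof of Theorem~\ref{th:static}(iii)]
We first show that for every $v\in\E$ there is a stable phase $u$ with $V(v,u)=0$. Suppose that $v$ is not a local minimiser of $\F$ in $C^2$. Take $\gamma_m\to v$ in $C^2$ with $\F(\gamma_m)<\F(v)$. By \eqref{eq:residual}, $V(v,\gamma_m)\to0$. The solution of \eqref{eq:scalar} that starts at $\gamma_m$ has a limit point $v_m\in\E$ with $\F(v_m)<\F(v)$, and $V(\gamma_m,v_m)=0$ by Lemma~\ref{lem:connect}(i). Infinitely many of the $v_m$ lie in one class, and for these $V(v,v_m)=0$.

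Since $\F$ takes finitely many values on $\E$, finitely many such steps lead to a local minimiser $u$. If $u$ were not constant, some derivative $\partial_iu$ would be a sign-changing element of the kernel of $-\Delta-F'(u)$. The lowest eigenvalue of this operator would then be negative, which contradicts minimality. So $u$ is constant. Since $F$ is a non-zero polynomial, minimality among constants means that $u$ is a stable phase.

Next we show that $V(u,\gamma)>0$ whenever $u$ is a stable phase and $\gamma\ne u$. The time-one map of \eqref{eq:scalar} is continuous on $\X$, by uniqueness and the compactness of $\{\I=0\}$. By parabolic regularity it is then continuous from $\X$ to $C(\TT^d)$. Comparison with spatially constant solutions now gives a closed ball $B\subset\X$ around $u$, with $\gamma\notin B$, from which all solutions converge to $u$, uniformly in the starting point.

Suppose that $V(u,\gamma)=0$, and take paths from $u$ to $\gamma$ whose costs tend to zero. Extend them into the past by the constant $u$, and shift time so that they first reach $\partial B$ at time $0$. A limit point is a solution of \eqref{eq:scalar} on $(-\infty,0]$ that stays in $B$ and ends on $\partial B$. This contradicts the uniform convergence to $u$.

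In particular, each stable phase forms a class of its own. Let $Y$ be the set of their indices, and let $S_i=W_i-\min_lW_l$. Suppose that $Y$ is a proper subset. The left-hand side of \eqref{eq:cut} is positive, because leaving a stable phase has positive cost. The right-hand side equals $\min_{l\notin Y}S_l$, because every class reaches a stable phase at no cost. Hence $S_l>0$ for all $l\notin Y$. If $\W(\gamma)=0$, it follows that $V(u,\gamma)=0$ for some stable phase $u$, and so $\gamma=u$.
\end{proof}

\appendix

\section{The superexponential replacement estimate}

The following estimate goes back to \cite{KOV}. We give a proof that covers several species and general reactions. For a local function $g$, let $\hat g(u)$ be its expectation under the product measure with marginal $u$.

\begin{lemma}\label{lem:replace}
Let $g$ be a local function, let $\psi$ be piecewise continuous on $\Omega_T$, and set
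\[
 R^{N,\e}:=\int_0^TN^{-d}\sum_x\psi(t,x/N)\,g(\tau_x\eta_t)\,dt-\int\psi\,\hat g(A_\e\rho^N).
\]
Then for every $\delta>0$,
\[
 \lim_{\e\to0}\limsup_{N\to\infty}N^{-d}\log\sup_\eta\PP_\eta\big(|R^{N,\e}|>\delta\big)=-\infty .
\]
\end{lemma}

\begin{proof}
By linearity we may take $g(\eta)=\prod_{y\in\Lambda'}\one\{\eta(y)=a_y\}$ for a finite set $\Lambda'$. Let $\ell:=\lfloor\e N\rfloor$. For an injection $z:\Lambda'\to\{0,\dots,\ell-1\}^d$, set $g_z(\eta):=\prod_y\one\{\eta(z_y)=a_y\}$, and let $\bar g$ be the average of $g_z$ over all such $z$. Expanding the product that defines $\hat g$ shows that $\bar g(\tau_x\eta_t)=\hat g(A_\e\rho^N(t,x/N))+O(1/\ell)$. The function $A_\e\rho^N(t)$ is Lipschitz with constant $C/\e$. Hence, up to an error that tends to zero uniformly as $N\to\infty$,
\[
 R^{N,\e}=\int_0^TZ_t(\eta_t)\,dt,\qquad Z_t(\eta):=N^{-d}\sum_x\psi(t,x/N)\,(g-\bar g)(\tau_x\eta).
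\]

Let $\pi$ be the uniform probability measure on configurations, and let $\|\cdot\|$ be the norm of $L^2(\pi)$. Take $f$ with $\|f\|=1$. For a bond $b$ write $f^b$ for $f$ composed with the exchange across $b$, and set $\mathcal D:=N^{2-d}\sum_b\|f^b-f\|^2$. Each reaction is injective on the configurations to which it applies. The generator $L_N$ therefore satisfies
\[
 \pi(fL_Nf)\le N^d\big(C-\tfrac12\mathcal D\big).
\]

For each $z$, the function $g_z$ is obtained from $g$ by exchanges across a sequence of at most $C\ell$ bonds $b_1,b_2,\dots$. Exchanges preserve $\pi$, so the Cauchy--Schwarz and triangle inequalities give
\[
 \big|\pi\big(f^2\,(g-g_z)\circ\tau_x\big)\big|\le2\sum_l\|f^{b_l+x}-f\| .
\]
For each $l$, the average over $x$ of $\|f^{b_l+x}-f\|$ is at most $\sqrt{\mathcal D}/N$. Hence $|\pi(f^2Z_t)|\le C\e\sqrt{\mathcal D}$, and
\[
 \pi\big(f\,(L_N\pm\e^{-1}N^dZ_t)f\big)\le N^d\big(C+C\sqrt{\mathcal D}-\tfrac12\mathcal D\big)\le CN^d .
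\]
By the Feynman--Kac formula and Gronwall's inequality in $L^2(\pi)$, the process started from $\pi$ satisfies
\[
 \mathbb E_\pi\exp\Big(\pm\e^{-1}N^d\int_0^TZ_t(\eta_t)\,dt\Big)\le e^{CN^d},
\]
where $C$ does not depend on $\e$. Finally, $\PP_\eta\le|\A|^{N^d}\PP_\pi$ for every $\eta$. By Markov's inequality, the upper limit in $N$ in the statement is at most $C-\delta/\e$.
\end{proof}

\end{document}
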